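\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{define}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\Vo}{V^{\rm out}}\newcommand{\Vi}{V^{\rm in}}

\begin{document}
\title[Non-uniqueness in law with general noise]{Non-uniqueness in law of Leray--Hopf solutions to two-dimensional hypodissipative Navier--Stokes equations with general noise}
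\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the stochastic Navier--Stokes equations on $\T^2$ with diffusion $(-\Delta)^m$, $0<m<1$, and no deterministic force. From a dense set of initial data we construct a continuum of Leray--Hopf solutions with mutually singular laws. The noise coefficient can be any continuous Hilbert--Schmidt valued map of linear growth if $m>\frac23$, and any Lipschitz one if $m>\frac12$. Every trace-class additive noise is allowed if $m\ge\frac12$, and every spatially homogeneous one if $m>\frac13$. For $m\le\frac12$ we treat all coefficients that are subcritical in a Besov scale.
\end{abstract}

\section{Introduction}

\subsection{Motivation from physics}
Random forcing is the usual way to supply energy to a turbulent flow \cite{N65}. In the plane, energy moves from small scales to large ones \cite{K67}, so an unresolved disturbance may eventually decide the behaviour of the whole flow. It is often hoped that noise averages such disturbances out and leaves the statistics determined by the initial state. We show that this fails for dissipation weaker than the Laplacian, even among solutions that obey the energy inequality, and with very few restrictions on the noise.

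\subsection{Previous results}
Let $\T^2=\R^2/2\pi\Z^2$ and $\Lambda=(-\Delta)^{1/2}$, and let $\PP$ be the Leray projection. We study
\begin{equation}\label{SNS}
du+\Lambda^{2m}u\,dt+\PP\dv(u\otimes u)\,dt=F(u)\,dB,\qquad \nabla\cdot u=0 .
\end{equation}
Martingale solutions exist by compactness \cite{FG95}. For $m\ge1$ and Lipschitz $F$, Leray--Hopf solutions are pathwise unique and hence unique in law (e.g., \cite{CM10}). For $m<1$, well-posedness is known under additional regularity \cite{CGV14,GR26}.

Hofmanov\'a, Zhu and Zhu \cite{HZZ19} proved non-uniqueness in law in three dimensions by convex integration; see \cite{HZZ21,CZZ24} for prescribed initial data. Building on \cite{HZZ19,LQ20}, Yamazaki \cite{Y20} proved it for \eqref{SNS} with $m\in(0,1)$ in two cases: $F(u)=u$, and additive noise with $\Tr((-\Delta)^{\sigma}GG^*)<\infty$ for some $\sigma>2-m$. His solutions have $H^\varepsilon$ regularity for a small $\varepsilon$, and are distinguished by an energy growth that the energy inequality forbids. For finite-energy solutions with $m=1$ see \cite{X26}. Convex integration has produced Leray--Hopf solutions in three dimensions for small $m$ \cite{CDD18,D19}, also with transport noise \cite{LRS24}.

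A second route, proposed by Jia and \v Sver\'ak \cite{JS15}, goes through instability in similarity variables. Vishik's unstable vortex \cite{V18} led to non-unique Leray--Hopf solutions with a singular deterministic force, in three dimensions \cite{ABC22} and in two dimensions for $m<1$ \cite{AC23,MS26}. The three-dimensional stochastic versions \cite{HZZ23,BJLZ23,CDZ25} retain such a force. Without force, there are now results for the deterministic three-dimensional equations \cite{HWY25,HQSZ26}, a dyadic model \cite{P25}, and the planar Euler equations \cite{Ch26,Co26}. Hou and Song \cite{HS26} constructed self-similar solutions of the planar hypodissipative equations and studied their non-uniqueness numerically.

We prove non-uniqueness in law for \eqref{SNS} in the Leray--Hopf class, and we weaken or remove the hypotheses of \cite{Y20} on the noise. Two difficulties are specific to this problem.

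\begin{remark}
Noise excites unstable modes. If a mode grows too fast, a solution can stay near the unstable flow only by anticipating the noise, and it is then not adapted. We therefore tune the amplitude of the flow so that its \emph{top} growth exponent is positive but small. Weakly unstable modes also appear in \cite{JS15}. Our flow is a vortex with structure at all scales, an idea also used in \cite{Co26}. Its instability is the long-wave instability of oscillating shear flows \cite{MS61,BFY99}.
\end{remark}

\begin{remark}
For $m<\frac23$ a trace-class noise is in general supercritical. By time $t$ it injects energy of order $t$, whereas the core of the vortex has energy $t^{(2-2m)/m}$. For $m\ge\frac12$ we place the vortex at a generic point, and use a weighted energy estimate to keep the injected energy away from the core. No regularity of the solution beyond the energy class is needed.
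\end{remark}

\section{Statement of main results}
Let $B$ be a cylindrical Wiener process on a Hilbert space $U$ with orthonormal basis $(e_k)$. Let $L^2_\sigma$ be the space of divergence-free fields in $L^2$. We always assume that
\begin{equation}\label{F}
F\colon L^2_\sigma\to L_2(U,L^2_\sigma)\ \text{ is continuous},\qquad \|F(u)\|_{L_2}\le C(1+\|u\|_2),
\end{equation}
where $L_2$ denotes Hilbert--Schmidt operators and $\|\cdot\|_p$ is the $L^p$ norm. Additive noise is the case $F\equiv G$.

\begin{define}
A \emph{Leray--Hopf solution} from $u^{\rm in}\in L^2_\sigma$ consists of a stochastic basis, a process $B$, and an adapted process $u$ with continuous paths in $H^{-3}$, such that:
\begin{enumerate}
\item $u(0)=u^{\rm in}$, and \eqref{SNS} holds in the sense of distributions;
\item $\mathbb E[\sup_{t\le T}\|u\|_2^{2q}+\int_0^T\|\Lambda^mu\|_2^2]<\infty$ for all $T,q\ge1$;
\item almost surely, for $t'=0$ and almost every $t'>0$, and for all $t\ge t'$,
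\begin{equation}\label{EI}
\|u(t)\|_2^2+2\int_{t'}^t\|\Lambda^mu\|_2^2\le\|u(t')\|_2^2+\int_{t'}^t\|F(u)\|_{L_2}^2+2\int_{t'}^t\langle u,F(u)dB\rangle .
\end{equation}
\end{enumerate}
We call $u^{\rm in}$ a \emph{branching point} if it admits Leray--Hopf solutions $u^c$, $c\in\R$, whose laws on $C([0,T];H^{-3})$ are mutually singular for every $T>0$.
\end{define}

\subsection{The case $m\ge\frac12$}
\begin{theorem}\label{T1}
Let $m\in[\frac12,1)$ and assume \eqref{F}. If $m\le\frac23$, assume also that $F$ is constant, or that $F$ is $\alpha$-H\"older continuous on bounded sets for some $\alpha\in(\frac{2-3m}{m},1]$. Then, for every $s\in[0,2-2m)$, the branching points in $H^s$ are dense in $H^s\cap L^2_\sigma$.
\end{theorem}

\subsection{The case $m\le\frac12$}
Fix $p\in[2,\infty)$ and let $\Delta_j$, $j\ge0$, be the Littlewood--Paley blocks. For a field $f$ and an operator $\Phi\in L_2(U,L^2_\sigma)$ put
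\[
\|f\|_{(s)}=\sup_j2^{js}\|\Delta_jf\|_p,\qquad |\Phi|=\Big(\sum_k|\Phi e_k|^2\Big)^{1/2},\qquad \|\Phi\|_{(s)}=\sup_j2^{js}\big\||\Delta_j\Phi|\big\|_p .
\]
The scaling-critical index is $s_c=1-2m+\frac2p$.

\begin{theorem}\label{T2}
Let $m\in(0,\frac12]$ and assume \eqref{F}. Suppose that for some $p\in[2,\infty)$ and $\sigma>s_c-m$,
\begin{equation}\label{sub}
\sup\{\|F(u)\|_{(\sigma)}:\|u\|_{(s_c)}\le M\}<\infty\qquad\text{for every }M .
\end{equation}
Then the conclusion of Theorem \ref{T1} holds.
\end{theorem}

\begin{corollary}\label{C}
Let $m\in(0,1)$ and assume \eqref{F}. Leray--Hopf solutions are non-unique in law, on every time interval $[0,T]$ and for a dense set of data, in each of these cases:
\begin{enumerate}
\item[(a)] $m>\frac23$, with no further assumption;
\item[(b)] $m>\frac12$ and $F$ is Lipschitz on bounded sets;
\item[(c)] $F\equiv G$, and either $m\ge\frac12$ or $\Tr((-\Delta)^\sigma GG^*)<\infty$ for some $\sigma>2-3m$;
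\item[(d)] $F\equiv G$, $GG^*$ commutes with translations, and either $m>\frac13$ or $\Tr((-\Delta)^\sigma GG^*)<\infty$ for some $\sigma>1-3m$;
\item[(e)] $F(u)e_k=\PP[f_k(\cdot,u)]$ with $(f_k)\colon\T^2\times\R^2\to\ell^2(\mathbb N;\R^2)$ Lipschitz, for instance $F(u)=u$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $m>\frac12$ every case falls under Theorem \ref{T1}. Let $m\le\frac12$. Case (c) follows from Theorem \ref{T1} if $m=\frac12$, and from Theorem \ref{T2} with $p=2$ otherwise. In (d) the function $|\Delta_jG|$ is constant, so $\|G\|_{(\sigma)}<\infty$ for every $p$, with $\sigma=0$ if $m>\frac13$. We take $p$ large. In (e) take $p>\frac1m$, so that $0<s_c<1$. Estimating first differences gives $\|F(u)\|_{(s_c)}\lesssim1+\|u\|_{(s_c)}$.
\end{proof}

\begin{remark}
Cases (c) and (e) contain both noises of \cite{Y20}. By (b) and the classical theory, for $m>\frac12$ and \emph{any} Lipschitz noise, Leray--Hopf solutions are unique in law for all data if and only if $m\ge1$.
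\end{remark}

\begin{remark}
The ideal statement would require only \eqref{F} for all $m\in(0,1)$. We prove it for $m>\frac23$, but not in general. In particular, additive noise violating \eqref{sub} remains open for $m<\frac12$. There the energy class no longer controls the cubic energy flux, which our proof of Theorem \ref{T1} uses. Also, our solutions are martingale solutions. Unlike \cite[Theorems 2.1 and 2.3]{Y20}, we do not assert adaptedness to the filtration of $B$.
\end{remark}

Section \ref{S3} introduces the vortex and states its linear theory. Theorems \ref{T1} and \ref{T2} are proved in Sections \ref{S4} and \ref{S5}. Section \ref{S6} proves that the vortex is unstable, and the Appendix proves the remaining lemmas.

\section{Preliminaries}\label{S3}
Throughout,
\[
\beta=2-2m,\qquad r=r(t)=t^{1/2m},\qquad\text{so that } t\,r^\beta=r^2,
\]
and $n=n(t)$ is the integer with $2^{-n}\le r<2^{1-n}$. On $\T^2$, $|x|$ is the distance to $0$, and we identify $\T^2$ with $[-\pi,\pi]^2$. Let $\chi\in C_c^\infty(B_1)$ be radial and equal to $1$ on $B_{1/2}$. Put $S_j=\chi(2^{-j}D)$, $\Delta_j=S_j-S_{j-1}$ and $f_j=\Delta_jf$. On $\T^2$ we use only $j\ge0$, and $\Delta_0=S_0$ is the mean.

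For $A\ge0$ and $\kappa>0$ define, on $\R^2$ and $\T^2$ respectively,
\begin{gather*}
\bar u(t,x)=A\int_{\R^2}\mathsf v(t,\xi)\sin(\xi\cdot x)\,d\xi,\qquad V(t,x)=A\sum_{\xi\in\Z^2\setminus\{0\}}\mathsf v(t,\xi)\sin(\xi\cdot x),\\
\mathsf v(t,\xi)=\xi^\perp|\xi|^{2m-4}\cos(\kappa\log|\xi|)\,e^{-t|\xi|^{2m}} .
\end{gather*}
Both solve the fractional heat equation. Moreover $\bar u=x^\perp\Omega(t,|x|)$, so $\bar u\cdot\nabla\bar u=-x\Omega^2$ is a gradient. With $\rho=e^{2\pi/\kappa}$ and $L=\rho^{2m}$ we have $\bar u(Lt,\rho x)=\rho^{1-2m}\bar u(t,x)$.

By Poisson summation $V_j=\sum_{l\in\Z^2}\bar u_j(\cdot+2\pi l)$ for $j\ge1$. For $W=\bar u$ or $V$, the blocks $W_j$ are odd, and integration by parts gives
\begin{equation}\label{blocks}
|\nabla^lW_j(t,x)|\lesssim_{l,\nu}2^{(2m-1+l)j}(1+2^j|x|+2^jr)^{-\nu}\qquad(l,\nu\ge0).
\end{equation}
Summing over $j$, and using oddness for the first bound,
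\begin{equation}\label{Vb}
|W|\lesssim|x|(r+|x|)^{-2m},\qquad|\nabla^lW|\lesssim(r+|x|)^{1-2m-l}\quad(l\ge1).
\end{equation}
In particular $\|\nabla W\|_\infty\lesssim1/t$. Also $\sup_t\|V\|_{(s_c)}<\infty$, and $V(0)\in H^s$ for $s<\beta$.

For $J\in\mathbb N$ put $\Vo=S_{n-J}V$ and $\Vi=V-\Vo$. Then $\Vo$ satisfies \eqref{Vb} with $2^Jr$ in place of $r$, uniformly in $J$, and
\begin{equation}\label{Vin}
|\Vi|+r|\nabla\Vi|\lesssim_{J,\nu}r^{1-2m}(1+|x|/r)^{-\nu}.
\end{equation}

By \eqref{blocks}, $e=V-\bar u$ is odd, and all its spatial derivatives are bounded on $[-4,4]^2$, uniformly in $t$. Since $\chi\bar u\cdot\nabla\bar u$ is a gradient on $\T^2$, we have
\begin{equation}\label{res}
\PP(V\cdot\nabla V)=\PP f^V,\qquad|\nabla^lf^V|\lesssim|x|^{1-2m-l}\quad(l\ge0),
\end{equation}
where $f^V=(1-\chi)V\cdot\nabla V+\chi(\bar u\cdot\nabla e+e\cdot\nabla\bar u+e\cdot\nabla e)$.

The linearization at $\bar u$ is
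\begin{equation}\label{lin}
\partial_tw+\Lambda^{2m}w+\PP(\bar u\cdot\nabla w+w\cdot\nabla\bar u)=0\qquad\text{on }\R^2 .
\end{equation}
Its last term equals $\bar u\cdot\nabla w+(2\PP-1)(w\cdot\nabla\bar u)$. So for $t>0$ it is a transport--diffusion equation with a smooth Lipschitz drift, perturbed by an operator bounded on every $H^l$. We use the following standard consequences of mollification and energy estimates. Weak solutions in $L^\infty_tL^2_\sigma$ exist, are unique, and satisfy the energy identity. The propagator $S(t,t')$ preserves each $H^l$, and maps $L^2$ into $H^l$ for $t>t'$.

On the complexification of $L^2_\sigma(\R^2)$ define
\[
(\mathcal M_Af)(x)=\rho\,(S(L,1)f)(\rho x).
\]
The dilation is unitary, so $\|\mathcal M_A^l\|=\|S(L^l,1)\|$.

\begin{proposition}\label{mode}
There is $\kappa=\kappa(m)$ with the following property. For every $\delta>0$ one can choose $A$ so that $\mathcal M_A$ has spectral radius $\rho^{\beta+3\delta}$ and an eigenvalue $\mu$ of that modulus. Moreover, \eqref{lin} has a solution $\zeta$ on $t>0$ with $\rho\zeta(Lt,\rho x)=\mu\zeta(t,x)$, whose real part $\bar\eta$ satisfies $\bar\eta(1)\ne0$ and
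\[
\|\nabla^l\bar\eta\|_2\lesssim_l r^{\beta+3\delta-l},\qquad\||x|\nabla\bar\eta\|_2\lesssim r^{\beta+3\delta}.
\]
\end{proposition}

This is proved in Section \ref{S6}. In the rest of this section $0<\delta\le m/10$, $A$ is as in the proposition, and $t\le1$. On $\T^2$ put $\eta=\PP(\chi\bar\eta)$. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{Leta}
We have $\|\eta\|_{H^l}\lesssim r^{\beta+3\delta-l}$, $\|(r+|x|)\nabla\eta\|_2\lesssim r^{\beta+3\delta}$, and
\begin{gather}
|\nabla\eta|\lesssim t^{-1}r^{3\delta}(1+|x|/r)^{-2/3},\label{etapt}\\
\|\partial_t\eta+\Lambda^{2m}\eta+\PP(V\cdot\nabla\eta+\eta\cdot\nabla V)\|_2\lesssim t^{-1}r^{\beta+4\delta}.\label{etares}
\end{gather}
\end{lemma}

\begin{lemma}\label{stab}
There is $\varepsilon_0>0$ such that the following holds. Let $0<t_0<t_1\le\varepsilon_0^{2m}$. Let $b$ be divergence-free and smooth in $x$, with $\|b(t)\|_{L^2(B_{r/\varepsilon_0})}\le\varepsilon_0r^\beta$ on $[t_0,t_1]$. Suppose that on $\T^2$
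\begin{equation}\label{inner}
\partial_tw+\Lambda^{2m}w+\PP((V+b)\cdot\nabla w+w\cdot\nabla V)=\PP h_1+\PP\dv h_2,\qquad w(t_0)=0,
\end{equation}
and that for $t\le t_1$, extending all functions by zero before $t_0$,
\[
\int_{t/2}^t\|h_1\|_2+\Big(\int_{t/2}^t\|\Lambda^{1-m}h_2\|_2^2\Big)^{1/2}\le\Gamma r^{\beta+4\delta}.
\]
Then $\|w(t)\|_2^2+\int_{t/2}^t\|\Lambda^mw\|_2^2\lesssim\Gamma^2r^{2\beta+8\delta}$, uniformly in $t_0,t_1,b$.
\end{lemma}

We tell solutions apart by the smoothed vorticity $\mathcal K_tf=t\curl e^{r^2\Delta}f$. Choose $l_i\to\infty$ with $(\mu/|\mu|)^{l_i}\to1$, and put $t_i=L^{-l_i}$, $r_i=r(t_i)$ and
\[
\Theta_i(x)=(\mathcal K_{t_i}V(t_i))(r_ix),\qquad H_i(x)=r_i^{-3\delta}(\mathcal K_{t_i}\eta(t_i))(r_ix).
\]
By the scaling of $\bar u$ and $\zeta$, the bounds on $e$, and the identity $\curl\eta=\curl(\chi\bar\eta)$,
\begin{equation}\label{lims}
\Theta_i\to\Theta=e^\Delta\curl\bar u(1),\qquad H_i\to H=e^\Delta\curl\bar\eta(1).
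\end{equation}
The first convergence is uniform on $\{r_ix\in[-4,4]^2\}$, together with all derivatives. The second is locally uniform, and the $H_i$ are uniformly bounded. Both limits are non-zero and real analytic, and $\Theta$ vanishes at infinity.

\section{Proof of Theorem \ref{T1}}\label{S4}

\subsection{Proof of Theorem \ref{T1} assuming Proposition \ref{P1}}\label{S41}

\subsubsection{Choice of parameters}
Put $a=\max\{0,4-6m+9\delta\}$. Take $\delta\in(0,\frac1{100})$ so small that $a=0$ if $m>\frac23$, and $a<\alpha(2m-\delta)$ if $m\le\frac23$ and $F$ is not constant. Then
\[
0\le a\le\tfrac54,\qquad a<2\beta,\qquad\vartheta:=\frac{2\beta-a+8\delta}{2m}\in(0,1),
\]
and $2m\vartheta=2m-\delta$ when $m\le\frac23$. Fix $A$ by Proposition \ref{mode}.

\subsubsection{Choice of the initial datum}
Let $g$ be smooth and divergence-free, and put $u_y=V(0,\cdot-y)+g$ and $\Phi_y=F(u_y)$.

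\begin{lemma}\label{centre}
For almost every $y\in\T^2$ we have $\int|x-y|^{-a}|\Phi_y|^2dx<\infty$.
\end{lemma}
\begin{proof}
If $a=0$ there is nothing to prove, and for constant $F$ we use Fubini's theorem. Otherwise $\frac12<m\le\frac23$ and $\beta<1$. By \eqref{blocks}, $\|u_y-u_{y'}\|_2\lesssim|y-y'|^\beta$. Hence $\|\Phi_y-\Phi_{y'}\|_{L_2}^2\lesssim|y-y'|^{a'}$, where $a'=2\alpha\beta$ satisfies $a<2m\alpha\le a'<2$.

Let $I(\varrho)=\int_{\T^2}\int_{B_\varrho(y)}|\Phi_y|^2dx\,dy$. For $\varrho\le h\le1$ and $|y'-y|<h$,
\[
\int_{B_\varrho(y)}|\Phi_y|^2\le2\int_{B_\varrho(y)}|\Phi_{y'}|^2+Ch^{a'}.
\]
Average over $y'\in B_h(y)$ and integrate in $y$. The set $B_h(y')\cap B_\varrho(x)$ has area at most $\pi\varrho^2$, and is empty if $|x-y'|>2h$. Therefore $I(\varrho)\le2(\varrho/h)^2I(2h)+Ch^{a'}$. Take $2h=K\varrho$ with $8K^{a'-2}\le\frac12$ and iterate. This gives $I(\varrho)\lesssim\varrho^{a'}$, and a dyadic sum in $\varrho$ finishes the proof.
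\end{proof}

We use the data $u^{\rm in}=u_y$, where $y$ satisfies Lemma \ref{centre} and $g$ vanishes near $y$. They are dense in $H^s\cap L^2_\sigma$ for $s<\beta\le1$. Indeed, let $g=\nabla^\perp\psi$ near a point $y_0$, with $\psi(y_0)=0$. Subtracting $\nabla^\perp(\chi(\frac{\cdot-y_0}{\varepsilon})\psi)$ makes $g$ vanish near $y_0$ and changes it by $O(\varepsilon^{1-s})$ in $H^s$. We then choose $y$ close to $y_0$. After a translation, we assume that $y=0$.

\subsubsection{Approximate solutions}
Fix $c\in\R$. For $N\in\mathbb N$ put $t_0=1/N$ and $u_N(t)=V(t_0)+g+c\eta(t_0)$ for $t\le t_0$. For $t>t_0$ let $u_N$ solve \eqref{SNS} with $F(u)$ replaced by
\[
F_N(t)=S_NF(u_N(t-t_0)).
\]
On each successive interval of length $t_0$, the process $\int F_NdB$ is already known and is a continuous path of trigonometric polynomials. Subtracting it leaves a deterministic equation, which has a global smooth solution by the maximum principle for the vorticity. So $u_N$ is adapted and continuous with values in $C^\infty$. Define
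\[
d_c(t,f)=\sup_{|x|\le r}|\mathcal K_t(f-V(t)-c\eta(t))(x)|.
\]

\begin{proposition}\label{P1}
For every $\varepsilon>0$ there is $T>0$ such that, for every $N>1/T$, with probability at least $1-\varepsilon$,
\begin{equation}\label{close}
d_c(t,u_N(t))\le r^{7\delta/2}\qquad\text{for all }t\in[1/N,T].
\end{equation}
\end{proposition}

\subsubsection{Passage to the limit}\label{limit}
We have $u_N(0)\to u^{\rm in}$ strongly in $L^2$. It\^o's formula gives the energy equality from time $t_0$ on. With \eqref{F}, it gives uniform moment bounds in $L^\infty_tL^2\cap L^2_tH^m$ and in $C^{1/4}_tH^{-3}$ on bounded intervals. The laws are therefore tight in $C_tH^{-3}\cap L^2_tL^2$, locally in time, as in \cite{FG95}. By Skorokhod's theorem we may assume that a subsequence of $(u_N,B)$ converges almost surely, with $u_N\to u^c$.

By \eqref{F}, $F_N\to F(u^c)$ in $L^2_tL_2$ and $F_N^*u_N\to F(u^c)^*u^c$ in $L^2_tU$, in probability. Hence the stochastic integrals converge in probability, locally uniformly in time (see \cite[Lemma 2.1]{DGT11}). Along a further subsequence, $\|u_N(t')\|_2\to\|u^c(t')\|_2$ for $t'=0$ and almost every $t'$. Lower semicontinuity now yields \eqref{EI}, so $u^c$ is a Leray--Hopf solution.

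The map $d_c(t,\cdot)$ is continuous on $H^{-3}$. By Proposition \ref{P1}, the law of $u^c$ thus gives full measure to
\begin{equation}\label{Ac}
\mathcal A_c=\{u: d_c(t_i,u(t_i))\le r_i^{7\delta/2}\text{ for all large }i\}.
\end{equation}
Suppose that a path lies in $\mathcal A_c\cap\mathcal A_{c'}$. Then \eqref{lims} gives $(c-c')H=0$ on $B_1$, and $c=c'$ by analyticity. The sets $\mathcal A_c$ are therefore disjoint. They depend only on the germ of the path at $t=0$, which proves Theorem \ref{T1}. \qed

\subsection{Proof of Proposition \ref{P1}}
Write $u=u_N$. Implicit constants may depend on $m,F,\delta,g,c$, but not on $N$ or $t$. Dependence on $J$ is indicated. We choose $J$ large and then $T$ small.

\subsubsection{Decomposition}
Put $b=u-V$. Let $z$ solve the linear equation
\begin{equation}\label{z1}
dz+\big[\Lambda^{2m}z+\PP((\Vo+b)\cdot\nabla z+z\cdot\nabla\Vo)\big]dt=\PP h\,dt+F_NdB,\qquad z(t_0)=0,
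\end{equation}
where $h=-f^V-\Lambda^{2m}g-(\Vo+b)\cdot\nabla g-g\cdot\nabla\Vo$. Then $w=b-g-z$ satisfies $w(t_0)=c\eta(t_0)$ and
\begin{equation}\label{w1}
\partial_tw+\Lambda^{2m}w+\PP((V+b)\cdot\nabla w+w\cdot\nabla V)=-\PP\dv(\Vi\otimes(g+z)+(g+z)\otimes\Vi).
\end{equation}
Define
\begin{gather*}
R=2^Jr,\qquad\phi=(R+|x|)^{-a/2},\qquad E=\|\phi z\|_2^2,\qquad D=\|\Lambda^m(\phi z)\|_2^2,\\
[f]=\|(r^{-1}+\Lambda)^mf\|_2,\qquad\text{so that }[f]^2\approx\|\Lambda^mf\|_2^2+t^{-1}\|f\|_2^2 .
\end{gather*}
Because $m\ge\frac12$ and $H^{1/2}\subset L^4$,
\begin{equation}\label{half}
\|f\|_3^3\lesssim r^{2m-1}\|f\|_2[f]^2,\qquad\|(r^{-1}+\Lambda)^{1-m}f\|_2\le r^{2m-1}[f].
\end{equation}
Let $\tau$ be the first time at which equality holds in one of
\begin{equation}\label{boot1}
E(t)+\int_{t_0}^tD\le t^\vartheta,\qquad\|w-c\eta\|_2\le r^{\beta+3\delta}.
\end{equation}
We work on $[t_0,\tau\wedge T]$. There $r^{a/2}E^{1/2}\le r^{\beta+4\delta}$ and $\|w\|_2\lesssim r^{\beta+3\delta}$.

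\subsubsection{Estimate of $w$}
The function $w-c\eta$ solves \eqref{inner} with $h_2=-\Vi\otimes z-z\otimes\Vi$. The term $h_1$ collects $\Vi\cdot\nabla g+g\cdot\nabla\Vi$, $c\,b\cdot\nabla\eta$ and $c$ times the residual in \eqref{etares}.

Since $|g|\lesssim|x|$, the first of these is $O_J(r^\beta)$ in $L^2$. By Lemma \ref{Leta} and $\frac a2<\frac23$,
\[
\|b\cdot\nabla\eta\|_2\lesssim\||x|\nabla\eta\|_2+E^{1/2}\|\phi^{-1}\nabla\eta\|_\infty+\|w\|_2\|\nabla\eta\|_\infty\lesssim_Jt^{-1}r^{\beta+4\delta}.
\]
By \eqref{Vin}, $|\Vi/\phi|+r|\nabla(\Vi/\phi)|\lesssim_Jr^{1-2m+a/2}$. Interpolation between $L^2$ and $H^1$, followed by \eqref{half}, gives $\|\Lambda^{1-m}h_2\|_2\lesssim_Jr^{a/2}[\phi z]$. Hence $\int_{t/2}^t\|\Lambda^{1-m}h_2\|_2^2\lesssim_Jr^{2\beta+8\delta}$.

Finally, $\|b\|_{L^2(B_{r/\varepsilon_0})}\lesssim_Jr^{\beta+3\delta}$. So Lemma \ref{stab} applies when $T$ is small. Together with Lemma \ref{Leta}, it gives
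\begin{equation}\label{west}
\|w-c\eta\|_2\lesssim_Jr^{\beta+4\delta},\qquad\int_{t/2}^t[w]^2\lesssim r^{2\beta+6\delta}.
\end{equation}

\subsubsection{Estimate of $z$}
We apply It\^o's formula to $E$, noting that $\partial_t\phi\le0$. As $\frac{3a}2<2$, the weights $\phi^2$ and $\phi^3$ belong to the Muckenhoupt class $A_1$, uniformly in $R$. Thus $S_N$, $\PP$ and the Riesz transforms are uniformly bounded on $L^2(\phi^2)$ and $L^{3/2}(\phi^3)$.

\emph{Noise.} We claim that $\|\phi|F_N|\|_2\lesssim1$. If $a=0$, this follows from \eqref{F}. If $F$ is constant, it is Lemma \ref{centre}. Otherwise $\frac12<m\le\frac23$, and $\|V(t)-V(0)\|_2^2\lesssim r^{2\beta}\le t$. So \eqref{boot1} gives $\|u(t')-u^{\rm in}\|_2^2\lesssim t^\vartheta$ for all $t'\le t$. By Lemma \ref{centre} and $a<2m\alpha\vartheta$,
\[
\|\phi|F_N|\|_2^2\lesssim\int|x|^{-a}|F(u^{\rm in})|^2+r^{-a}t^{\alpha\vartheta}\lesssim1 .
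\]

\emph{Source.} We have $|h|\lesssim|x|^{1-2m}+|z|+|w|$. Since $a<2\beta$, it follows that $\|\phi\PP h\|_2\lesssim1$.

\emph{Dissipation.} Integrating over $x\in\T^2$ and $x'\in\R^2$,
\[
\langle\Lambda^{2m}z,\phi^2z\rangle=D-c_m\iint z(x)\cdot z(x')\frac{(\phi(x)-\phi(x'))^2}{|x-x'|^{2+2m}}.
\]
With $\lambda=|x-x'|/R$ we have $(\phi(x)-\phi(x'))^2\lesssim\phi(x)\phi(x')\min\{\lambda^2,\lambda^{a/2}\}$. As $\frac a2<2m<2$, Schur's test bounds the double integral by $CR^{-2m}E$.

\emph{Transport and pressure.} The term $z\cdot\nabla\Vo$ contributes directly at most $CR^{-2m}E$. Integrating by parts, a drift $W$ and the associated pressure $\pi$ contribute at most
\[
C\int(|W||z|+|\pi|)\,|z|\,|\nabla\phi^2|,
\]
where $\pi$ is a double Riesz transform of $W\otimes z$. The pressure generated by $z\cdot\nabla\Vo$ has the same form, with $W=\Vo$.

For $W=\Vo$ or $g$ we use $\|W\|_\infty\lesssim R^{1-2m}$ and $|\nabla\phi^2|\lesssim\phi^2/R$. The contribution is again at most $CR^{-2m}E$.

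For $W=z+w$ we use $|\nabla\phi^2|\lesssim r^{a/2-1}\phi^3$. By H\"older's inequality, \eqref{half} and \eqref{boot1}, the contribution is at most a constant times
\[
r^{a/2-1}\big(\|\phi z\|_3^3+r^{-3a/2}\|w\|_3^3\big)\lesssim r^{4\delta}[\phi z]^2+r^{3\delta-a}[w]^2 .
\]

Collecting these bounds, with $C$ independent of $J$,
\begin{equation}\label{Eineq}
dE+2D\,dt\le C\big(2^{-2mJ}t^{-1}E+r^{4\delta}[\phi z]^2+r^{3\delta-a}[w]^2+1\big)dt+d\mathfrak m .
\end{equation}
Here $\mathfrak m$ is a martingale, stopped at $\tau\wedge T$, with $d\langle\mathfrak m\rangle\lesssim t^\vartheta dt$.

\subsubsection{Conclusion}
Apply Doob's inequality on each interval $[0,2^{-i}]$ with $2^{-i}\le2T$. Outside an event of probability $O(T^{1-\vartheta})$, we get $|\mathfrak m(t)|\le t^\vartheta/10$ for all $t$. Integrating \eqref{Eineq} and using \eqref{boot1} and \eqref{west},
\[
E(t)+\int_{t_0}^tD\le\Big(C2^{-2mJ}+Cr^\delta+Ct^{1-\vartheta}+\frac1{10}\Big)t^\vartheta\le\frac12t^\vartheta
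\]
for $J$ large and $T$ small. With \eqref{west}, both inequalities in \eqref{boot1} are strict, so $\tau>T$. Finally, $u-V-c\eta=g+z+(w-c\eta)$, and therefore
\[
d_c(t,u)\lesssim_Jt+tr^{-2}\big(r^{a/2}E^{1/2}+\|w-c\eta\|_2\big)\lesssim_Jr^{4\delta}.
\]
This gives \eqref{close} for small $T$. \qed

\section{Proof of Theorem \ref{T2}}\label{S5}

\subsection{Proof of Theorem \ref{T2} assuming Proposition \ref{P2}}
Choose $\delta\in(0,m/10]$ with $\sigma+m\ge s_c+7\delta$, and fix $A$ by Proposition \ref{mode}. Let $u^{\rm in}=V(0)+g$, where $g$ is any smooth divergence-free field. These data are dense in $H^s\cap L^2_\sigma$ for $s<\beta$. Define $u_N$ as in Section \ref{S41}.

The core of the vortex may now be carried further than its own radius. We therefore put
\[
d_c(t,f)=\min_{X\in\T^2}\|\mathcal K_t(f(\cdot+X)-V(t)-c\eta(t))\|_\infty .
\]

\begin{proposition}\label{P2}
The statement of Proposition \ref{P1} holds in this setting.
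\end{proposition}

As in Section \ref{limit}, we obtain Leray--Hopf solutions $u^c$ concentrated on the sets \eqref{Ac}. It remains to prove that these sets are disjoint. If a path lies in $\mathcal A_c\cap\mathcal A_{c'}$, there are $\xi_i$ with $r_i\xi_i\in[-\pi,\pi]^2$ such that, uniformly on $\R^2$,
\[
\Theta_i(\cdot+\xi_i)-\Theta_i=r_i^{3\delta}\big(cH_i-c'H_i(\cdot+\xi_i)\big)+o(r_i^{3\delta}).
\]
Since $\Theta$ is non-zero and vanishes at infinity, \eqref{lims} forces $\xi_i\to0$. No directional derivative of $\Theta$ vanishes identically, so $\xi_i=O(r_i^{3\delta})$. Passing to a subsequence gives $\xi\cdot\nabla\Theta=(c-c')H$ for some $\xi\in\R^2$.

Now $H\in\dot H^{-1}(\R^2)$. On the other hand, near the origin $|\widehat\Theta(k)|\approx|k|^{2m-2}|\cos(\kappa\log|k|)|$. Since $m\le\frac12$, this shows that $\xi\cdot\nabla\Theta\notin\dot H^{-1}$ unless $\xi=0$. Hence $\xi=0$ and $c=c'$. \qed

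\subsection{Proof of Proposition \ref{P2}}

\subsubsection{Choice of parameters}
Put $s_0=s_c+3\delta$ and $s=s_c+4\delta$, and fix $s'$ with $\max\{1,s\}<s'<1+\frac2p$. Note that $s'-s_c<2m$. For $\varsigma\in\{s_0,s,s'\}$ the number $\theta=\varsigma-\frac2p$ lies in $(0,1)$. Writing $\ell f=(S_nf)(0)$, the embedding into $C^\theta$ gives
\begin{equation}\label{hold}
|f(x)-\ell f|\lesssim(r+|x|)^\theta\|f\|_{(\varsigma)}.
\end{equation}
We choose large constants $K,J,M$ in this order, and then $T$ small. Implicit constants are independent of $N$, and dependence on $M$ is indicated.

\subsubsection{Decomposition}
For a path $X(t)$ with $X(t_0)=0$, put $q=u_N(t,\cdot+X)-V$ and $b=q-\dot X$. Define
\[
\mathcal L_Wf=\Lambda^{2m}f+\PP\big((W+b)\cdot\nabla f+(f-\ell f)\cdot\nabla W\big).
\]
Let $\tilde F_N$ be $F_N$ translated by $X$. We determine $(X,z,y)$ by
\begin{align}
&dz+(\mathcal L_Vz+Kt^{-1}z)\,dt=\tilde F_NdB,&&z(t_0)=0,\label{z2}\\
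&\partial_ty+\mathcal L_{\Vo}y=Kt^{-1}z-\PP f^V,&&y(t_0)=g,\label{y2}\\
&\dot X=\ell(z+y).\notag
\end{align}
In the original coordinates these equations are linear in $(z,y)$, and $X$ enters only through translations of smooth coefficients and the point at which $\ell$ is evaluated. A pathwise contraction argument in $X$ gives a unique adapted solution. It is global because the linear estimates are uniform in $X$.

Put $w=q-z-y$ and $v=y+w$. Then $w(t_0)=c\eta(t_0)$, and
\begin{gather}
\partial_tw+\Lambda^{2m}w+\PP((V+b)\cdot\nabla w+w\cdot\nabla V)=-\PP(\Vi\cdot\nabla y+(y-\ell y)\cdot\nabla\Vi),\label{w2}\\
\partial_tv+\mathcal L_Vv=Kt^{-1}z-\PP f^V-\ell w\cdot\nabla V.\label{v2}
\end{gather}
Let $\tau$ be the first time at which equality holds in one of
\begin{equation}\label{boot2}
\|q\|_{(s_0)}\le M,\qquad\|w-c\eta\|_2\le r^{\beta+3\delta}.
\end{equation}
By Lemma \ref{Leta}, $\|\eta\|_{(s_0)}\lesssim1$, so $\tau>t_0$ for large $M$. We work on $[t_0,\tau\wedge T]$. There \eqref{sub} gives $\|\tilde F_N\|_{(\sigma)}\lesssim_M1$.

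By \eqref{res}, the second differences of $f^V$ with step $h$ are $O(|h|^{s_c})$ in $L^p$; to see this, split the integral at $|x|=3|h|$. As $0<s_c<2$, we obtain $\|\PP f^V\|_{(s_c)}\lesssim1$.

\subsubsection{Frequency-localized estimates}
Write $x_j=2^{2mj}t$, and put $\lambda^V=x_j^{-1/2}$ and $\lambda^{\Vo}=2^{-mJ/2}x_j^{-3/4}$.

\begin{lemma}\label{comm}
Let $W\in\{V,\Vo\}$, and let $f$ be smooth and divergence-free. Then $\Delta_j\mathcal L_Wf=\Lambda^{2m}f_j+U_j\cdot\nabla f_j+R_j$, where $U_j$ is divergence-free and, for $\varsigma\in\{s_0,s,s'\}$,
\[
2^{j\varsigma}\|R_j\|_p\lesssim2^{2mj}(\lambda^W+M2^{-3\delta j})\|f\|_{(\varsigma)} .
\]
\end{lemma}
\begin{proof}
Normalize $\|f\|_{(\varsigma)}=1$. The constant drift $\dot X$ commutes with $\Delta_j\PP$. Let $Y$ be the $i$-th block of $q$ or of $V$, with $\|Y\|_p\lesssim\gamma_i2^{-is_c}$. Bernstein's inequality gives $\|\nabla Y\|_\infty\lesssim\gamma_i2^{2mi}$. We include $Y$ in $U_j$ when $i\le j-4$. Its contribution to $\|R_j\|_p$ is bounded as follows.
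\begin{itemize}
\item If $i\le j-4$, it is the commutator $[\Delta_j\PP,Y\cdot\nabla]$ applied to the blocks $f_l$ with $|l-j|\le2$. The bound is $\gamma_i2^{2mi}2^{-j\varsigma}$.
\item If $|i-j|\le3$, the bound is $\|Y\|_p\|\nabla S_{j+5}f\|_\infty\lesssim\gamma_i2^{2mj}2^{-j\varsigma}$.
\item If $i\ge j+4$, we use the divergence form and Bernstein's inequality from $L^{p/2}$ to $L^p$. The bound is $2^{j(1+2/p)}\gamma_i2^{-i(s_c+\varsigma)}\le\gamma_i2^{2mj}2^{-i\varsigma}$.
\end{itemize}
For $q$ we have $\gamma_i=M2^{-3\delta i}$, and we sum over $i$. For $V$ we may take $\gamma_i=(2^ir)^{-m}$.

The term $\Delta_j\PP((f-\ell f)\cdot\nabla V_i)$ obeys the same three bounds. In the first and third cases the constant $\ell f$ does not contribute, and in the second we use \eqref{hold} and \eqref{blocks}. Altogether, $V_i$ contributes at most $C2^{-m|i-j|}2^{2mj}x_j^{-1/2}$ to $2^{j\varsigma}\|R_j\|_p$. Summing over all $i$ gives the claim for $V$. Summing over $i\le n-J$ gives $C2^{2mj}\min\{x_j^{-1/2},2^{-mJ}x_j^{-1}\}\le C2^{2mj}\lambda^{\Vo}$.
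\end{proof}

Test the equation for $f_j$ against $|f_j|^{p-2}f_j$. The drift $U_j$ drops out, and Lemma \ref{bern} provides damping at rate $c_02^{2mj}$ for $j\ge1$. For $j=0$ we add this damping to both sides and absorb it into the bound for $R_j$. Thus $\partial_tf+\mathcal L_Wf=h$ implies
\begin{equation}\label{ode}
\frac d{dt}\|f_j\|_p+c_02^{2mj}\|f_j\|_p\le\|h_j\|_p+C2^{(2m-\varsigma)j}(\lambda^W+M2^{-3\delta j})\|f\|_{(\varsigma)}.
\end{equation}
We shall also use that $2^{-3\delta j}=r^{3\delta}x_j^{-3\delta/2m}$ and that
\begin{equation}\label{int}
\sup_{x>0}\int_0^xe^{-c_0(x-x')/2}(x')^{-\gamma}dx'<\infty\qquad(0\le\gamma<1).
\end{equation}

\subsubsection{Estimate of $z$}
Put $\nu_j=c_02^{2mj}+K/t$. For $K$ large and then $T$ small, $C2^{2mj}(\lambda^V+M2^{-3\delta j})\le\nu_j/2$. Let
\[
\epsilon_j=2^{-j(\sigma+m)}(2^jr)^\delta,\qquad a_j=(\|z_j\|_p^p+\epsilon_j^p)^{1/p}.
\]
Since $z_j$ lies in a finite-dimensional space, It\^o's formula applies to $a_j$. The It\^o correction is at most $C\||\Delta_j\tilde F_N|\|_p^2/\epsilon_j\lesssim_M\nu_j\epsilon_j$. Also $\dot\epsilon_j\le\nu_j\epsilon_j$ and $a_j^{1-p}\|z_j\|_p^p\ge a_j-\epsilon_j$. Arguing as for \eqref{ode}, we obtain
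\[
da_j+\nu_ja_j\,dt\le\nu_j\big(\tfrac122^{-js}\|z\|_{(s)}+C_M\epsilon_j\big)dt+d\mathfrak m_j,\qquad d\langle\mathfrak m_j\rangle\lesssim_M2^{-2j\sigma}dt,
\]
where $\mathfrak m_j$ is a martingale stopped at $\tau\wedge T$.

By Kolmogorov's criterion and a union bound, there is $\Gamma=\Gamma(M,\varepsilon)$ such that, with probability at least $1-\varepsilon$,
\[
|\mathfrak m_j(t)-\mathfrak m_j(t')|\le\Gamma2^{-j(\sigma-\delta)}|t-t'|^{(m-\delta)/2m}\qquad\text{for all }j,t,t'.
\]
We restrict to this event. Integration by parts shows that $\int_{t_0}^t\exp(-\int_{t'}^t\nu_j)\,d\mathfrak m_j(t')$ is an average of increments $\mathfrak m_j(t)-\mathfrak m_j(t')$. The averaging measure gives mass at most $\exp(-c_02^{2mj}h)$ to $\{t-t'>h\}$. So this integral is bounded by
\[
C\Gamma2^{-j(\sigma-\delta)}\min\{r,2^{-j}\}^{m-\delta}\le C\Gamma r^\delta2^{-js},
\]
because $\sigma+m\ge s+3\delta$. Moreover, $\epsilon_j$ is increasing and $\epsilon_j\le r^\delta2^{-js}$. Duhamel's formula now gives $\sup_{[t_0,t]}\|z\|_{(s)}\le\frac12\sup_{[t_0,t]}\|z\|_{(s)}+C_{M,\Gamma}r^\delta$. For small $T$ we conclude that
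\begin{equation}\label{zest}
\|z\|_{(s)}\le r^{\delta/2}.
\end{equation}

\subsubsection{Estimate of $y$}
Put $\varpi_j=2^{js}(1+2^jr)^{s'-s}$ and
\[
\mathcal N=\sup_j\varpi_j\|y_j\|_p\approx\|y\|_{(s)}+r^{s'-s}\|y\|_{(s')}.
\]
For $t'\le t$ we have $\varpi_j(t)\lesssim\varpi_j(t')e^{c_02^{2mj}(t-t')/2}$. Using \eqref{zest}, $s'-s_c<2m$ and $r\le x_j^{1/2m}$, the source $h$ in \eqref{y2} satisfies
\[
\varpi_j\|h_j\|_p\lesssim K2^{2mj}(1+x_j^{\delta/4m-1}).
\]
Apply \eqref{ode} with $\varsigma=s$ and $\varsigma=s'$, and use \eqref{int}. This gives
\[
\sup\mathcal N\lesssim\|g\|_{(s')}+K+\big(2^{-mJ/2}+Mr(T)^{3\delta}\big)\sup\mathcal N .
\]
For $J$ large and $T$ small, therefore,
\begin{equation}\label{yest}
\|y\|_{(s)}+r^{s'-s}\|y\|_{(s')}\lesssim1 .
\end{equation}

\subsubsection{Estimate of $w$}
Let $\theta=s-\frac2p=1-2m+4\delta$. Since $s'>1$, \eqref{yest} gives $\|\nabla S_ny\|_\infty\lesssim r^{\theta-1}$ and $\|\nabla(1-S_n)y\|_p\lesssim r^{s-1}$. With \eqref{Vin} and \eqref{hold}, the right side of \eqref{w2} is $O(t^{-1}r^{\beta+4\delta})$ in $L^2$.

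Next, $b=(z+y-\ell(z+y))+w$. By \eqref{hold}, \eqref{boot2} and Lemma \ref{Leta},
\begin{gather*}
\|b\|_{L^2(B_{r/\varepsilon_0})}\lesssim r^{\beta+3\delta},\\
\|b\cdot\nabla\eta\|_2\lesssim r^{\theta-1}\|(r+|x|)\nabla\eta\|_2+\|w\|_2\|\nabla\eta\|_\infty\lesssim t^{-1}r^{\beta+6\delta}.
\end{gather*}
Lemma \ref{stab} and \eqref{etares} now yield
\begin{equation}\label{west2}
\|w-c\eta\|_2\lesssim r^{\beta+4\delta}.
\end{equation}

\subsubsection{Conclusion}
Fix a large $x_*$. If $x_j\le x_*$, then \eqref{yest} and Bernstein's inequality give
\[
2^{js_0}\|v_j\|_p\lesssim1+2^{j(\beta+3\delta)}\|w\|_2\lesssim_{x_*}1 .
\]
If $x_j>x_*$, we apply \eqref{ode} to \eqref{v2} with $\varsigma=s_0$, starting at time $\max\{t_0,x_*2^{-2mj}\}$. From then on $\lambda^V\le x_*^{-1/2}$. We also have $|\ell w|\lesssim r^{1-2m+3\delta}$, so by \eqref{blocks} and \eqref{zest} the source satisfies $2^{js_0}\|h_j\|_p\lesssim2^{2mj}$. Combining the two cases,
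\[
\sup\|v\|_{(s_0)}\le C(x_*)+C\big(x_*^{-1/2}+Mr(T)^{3\delta}\big)\sup\|v\|_{(s_0)}.
\]
Hence $\|q\|_{(s_0)}\le C_*$, with $C_*$ independent of $M$. Take $M=2C_*$. With \eqref{west2}, both inequalities in \eqref{boot2} are strict for small $T$, so $\tau>T$. Finally,
\[
d_c(t,u_N)\lesssim tr^{\theta-1}\|z+y\|_{(s)}+tr^{-2}\|w-c\eta\|_2\lesssim r^{4\delta},
\]
which gives \eqref{close}. \qed

\section{Proof of Proposition \ref{mode}}\label{S6}
This section is deterministic, and its auxiliary notation is local to it.

\subsection{The profile for large $\kappa$}
Polar integration gives
\[
\Omega(t,\varrho)=2\pi A\int_0^\infty k^{2m-2}\cos(\kappa\log k)\,e^{-tk^{2m}}\frac{J_1(k\varrho)}\varrho\,dk,
\]
which is a radial Fourier transform in $\R^4$. Let $P_t$ be the kernel of $e^{-t\Lambda^{2m}}$ on $\R^4$. The Fourier transform of $|\xi|^{2m-4-i\kappa}$ in $\R^4$ is a non-zero multiple of $|x|^{-2m+i\kappa}$. So $\Omega=A\re(c_\kappa P_t*|\cdot|^{-2m+i\kappa})$ for some $c_\kappa\ne0$.

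For $x\in\R^4$ with $|x|=e^s$, put $\mathfrak a_\kappa(s)=e^{-i\kappa s}(P_{\kappa^{-2m}}*|\cdot|^{-2m+i\kappa})(x)$. By scaling,
\begin{equation}\label{prof}
\Omega(t,\kappa re^s)=A'\,t^{-1}\Omega_\varphi(s),\qquad\Omega_\varphi(s)=\re\big(e^{i\varphi+i\kappa s}\mathfrak a_\kappa(s)\big),
\end{equation}
where $A'=A|c_\kappa|\kappa^{-2m}$ and $\varphi=\arg c_\kappa+\kappa\log(\kappa r)$. We claim that
\begin{equation}\label{env}
\mathfrak a_\kappa\to\mathfrak a(s)=e^{-2ms}\exp(-e^{-2ms})\qquad\text{uniformly on }\R\text{ as }\kappa\to\infty .
\end{equation}

Since $|x|^{-2m}$ is superharmonic in $\R^4$, we have $|\mathfrak a_\kappa|\le e^{-2ms}$. Next, $\Delta|x|^{\beta+i\kappa}=(\beta+i\kappa)(\beta+2+i\kappa)|x|^{-2m+i\kappa}$, so
\[
\mathfrak a_\kappa(s)=\frac{\kappa^2}{(\beta+i\kappa)(\beta+2+i\kappa)}\int\Delta P_1(y)\,\Big|x-\frac y\kappa\Big|^\beta\Big(\frac{|x-y/\kappa|}{|x|}\Big)^{i\kappa}dy .
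\]
As $|\Delta P_1(y)|\lesssim(1+|y|)^{-6-2m}$, this gives $|\mathfrak a_\kappa|\lesssim e^{\beta s}+\kappa^{-\beta}$. By dominated convergence, the right side tends locally uniformly to $-|x|^\beta\int\Delta P_1(y)e^{-iy\cdot x/|x|^2}dy=\mathfrak a(s)$. These three facts prove \eqref{env}. Note that $\max\mathfrak a=e^{-1}$.

\subsection{Instability of the frozen profiles}
For an integer $k\ge2$, let $\mathcal H$ be the space of functions $Z(\varrho)e^{ik\theta}$ in $L^2(\R^2)$, where $\varrho=e^s$. The Euler equations linearized at $x^\perp\Omega_\varphi$ have, in vorticity form, the generator
\[
\mathcal E_\varphi Z=-ik\Omega_\varphi Z+ik(\Omega_\varphi''+2\Omega_\varphi')e^{-2s}\psi,\qquad\psi''-k^2\psi=e^{2s}Z .
\]
Primes denote $\partial_s$. The map $Z\mapsto e^{-s}\psi$ is bounded from $\mathcal H$ to $H^2(ds)$, because $k\ge2$. By \eqref{Vb}, $\Omega_\varphi''+2\Omega_\varphi'$ vanishes at $\pm\infty$. Hence $\mathcal E_\varphi$ is bounded, skew-adjoint modulo a compact operator, and norm-continuous in $\varphi$. Its spectrum in the open right half-plane consists of isolated eigenvalues of finite multiplicity.

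\begin{lemma}\label{gap}
There are $k$, $\kappa$ and $\gamma>0$ such that, for every $\varphi$, the spectrum of $\mathcal E_\varphi$ avoids the line $\re\lambda=\gamma$ and meets the half-plane $\re\lambda>\gamma$.
\end{lemma}
\begin{proof}
Write $\lambda=-ikz$ with $\im z>0$, and put $W=\Omega_\varphi-z$. The eigenvalue equation is Rayleigh's equation $W(\psi''-k^2\psi)=(W''+2W')\psi$. For $f=\psi/W$ and $g=W^2(f'-f)$ it becomes
\begin{equation}\label{sys}
f'=f+W^{-2}g,\qquad g'=(k^2-1)W^2f-g .
\end{equation}
This system contains no derivatives of $W$. Its limiting matrices at $\pm\infty$ have eigenvalues $\pm k$. So $\lambda$ is an eigenvalue exactly when \eqref{sys} has a non-zero solution decaying at both ends. For such a solution, integrating $(g\bar f)'$ gives
\[
\int W^2\big((k^2-1)|f|^2+|W|^{-4}|g|^2\big)ds=0 .
\]
For large $\kappa$ we have $|\Omega_\varphi|\le\frac12$. If $|z|>2$, then $\re(W^2/z^2)>0$, which is impossible. Thus $|z|\le2$.

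The \emph{averaged system} is \eqref{sys} with $W^{\pm2}$ replaced by $\frac1{2\pi}\int_0^{2\pi}(\mathfrak a(s)\cos\theta-z)^{\pm2}d\theta$. By \eqref{env}, the coefficients of \eqref{sys} converge weak-$*$ to the averaged ones as $\kappa\to\infty$, along any sequence of phases.

Let $\mathcal O=\{|\re z|<3,\ \frac1{10}<\im z<3\}$. For $|s|\ge s_1$ and $\kappa$ large, both coefficient matrices are as close as we wish to the constant matrix obtained with $W=-z$, uniformly on $\mathcal O$. That matrix has eigenvectors $(1,(\pm k-1)z^2)$. A contraction argument gives a unique decaying solution $Y^\pm$ on $\{\pm s\ge s_1\}$ whose component along the decaying eigenvector is $1$ at $s=\pm s_1$. These solutions are holomorphic in $z$ and obey uniform exponential bounds.

Extend $Y^\pm$ to $\R$, and let $\mathcal D_{\kappa,\varphi}(z)$ and $\mathcal D_\infty(z)$ denote $\det(Y^-,Y^+)(0)$ for the two systems. Their zeros correspond to solutions decaying at both ends. By the Arzel\`a--Ascoli theorem and uniqueness, the solutions $Y^\pm$ converge to the averaged ones. Hence $\mathcal D_{\kappa,\varphi}\to\mathcal D_\infty$ locally uniformly on $\mathcal O$, uniformly in $\varphi$.

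For $z=iy$ the two averages are $\frac12\mathfrak a^2-y^2$ and $-y(y^2+\mathfrak a^2)^{-3/2}$. The averaged system is then the Euler--Lagrange equation of the quadratic form
\[
\int\frac{(y^2+\mathfrak a^2)^{3/2}}y|f'-f|^2+(k^2-1)\Big(y^2-\frac{\mathfrak a^2}2\Big)|f|^2\,ds\qquad\text{on }H^1(\R).
\]
Its essential spectrum is positive, since $\mathfrak a$ vanishes at $\pm\infty$. At $y=1$ the form is coercive, so $\mathcal D_\infty(i)\ne0$. At $y=\frac15$ it takes a negative value once $k$ is large, since $\frac1{25}<\frac1{2e^2}$. Fix such a $k$. By continuity, the bottom of the spectrum equals $0$ for some $y_*\in(\frac15,1)$. It is then an eigenvalue, so $\mathcal D_\infty(iy_*)=0$.

Choose $y_0\in(\frac1{10},\frac15)$ such that $\mathcal D_\infty$ has no zero with $\im z=y_0$. By Hurwitz's theorem, the lemma holds for large $\kappa$ with $\gamma=ky_0$.
\end{proof}

\subsection{Growth for large amplitude}
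Fix $k,\kappa,\gamma$ as in Lemma \ref{gap}, and let $\varrho(A)$ be the spectral radius of $\mathcal M_A$. We prove that $\varrho(A)\to\infty$ as $A\to\infty$, using an indefinite Lyapunov form as in \cite{DK74}.

Let $\mathcal B=\mathcal E_\varphi-\gamma$, and let $\Pi_\pm$ be its spectral projections for the right and left half-planes. Define
\[
Q_\varphi=2\gamma\int_0^\infty\Big[(e^{-\tau\mathcal B}\Pi_+)^*e^{-\tau\mathcal B}\Pi_+-(e^{\tau\mathcal B}\Pi_-)^*e^{\tau\mathcal B}\Pi_-\Big]d\tau .
\]
Then $Q_\varphi\mathcal B+\mathcal B^*Q_\varphi=2\gamma(\Pi_+^*\Pi_++\Pi_-^*\Pi_-)\ge\gamma$, and $Q_\varphi$ is positive on the range of $\Pi_+\neq0$. Modulo compact operators, $\Pi_-$ is the identity and $e^{\tau\mathcal B}$ is $e^{-\gamma\tau}$ times a unitary operator. Hence $Q_\varphi=-1+K_\varphi$, where $K_\varphi$ is compact, self-adjoint, periodic and norm-continuous in $\varphi$.

By uniform approximation, we may assume that $K_\varphi$ is smooth in $\varphi$ and has range in a fixed finite-dimensional subspace of $\mathcal H\cap C_c^\infty$. If the approximation is close enough, we still have $Q_\varphi\mathcal B+\mathcal B^*Q_\varphi\ge\gamma/2$, and each $Q_\varphi$ still takes a positive value.

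Let $w$ solve \eqref{lin} with $\curl w(1)\in\mathcal H\cap C_c^\infty$. Put $\tau=\log t$ and $Z(\tau,x)=\kappa r\,(\curl w)(t,\kappa rx)$. Then $Z\in\mathcal H$, and by \eqref{prof},
\[
\partial_\tau Z=A'\mathcal E_\varphi Z+\mathcal GZ,\qquad\mathcal G=\tfrac1{2m}(1+x\cdot\nabla)-\kappa^{-2m}\Lambda^{2m},\qquad\partial_\tau\varphi=\tfrac\kappa{2m}.
\]
The operator $\mathcal G$ is dissipative, so it contributes with a good sign to the derivative of $-\|Z\|_2^2$. The operators $K_\varphi\mathcal G$ and $\partial_\varphi K_\varphi$ are bounded. Therefore
\[
\frac d{d\tau}\langle Q_\varphi Z,Z\rangle\ge2A'\gamma\langle Q_\varphi Z,Z\rangle+\Big(\frac{A'\gamma}2-C\Big)\|Z\|_2^2,
\]
with $C$ independent of $A$. Take $A$ large, and choose the datum with $\langle Q_\varphi Z,Z\rangle>0$. Then
\[
t^{2A'\gamma}\lesssim\langle Q_\varphi Z,Z\rangle\le\langle K_\varphi Z,Z\rangle\lesssim r^{-2}\|w(t)\|_2^2\qquad(t\ge1),
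\]
where the last step integrates by parts against the range of $K_\varphi$. Hence $\varrho(A)\ge L^{A'\gamma}$.

\subsection{Choice of the amplitude}
Lemma \ref{cpt}(a) shows that $A\mapsto\mathcal M_A$ is strongly continuous. Fix $A_1$ and $\epsilon>0$. There is an orthogonal projection $\Pi$ onto a finite-dimensional space of divergence-free $C_c^\infty$ fields such that
\begin{equation}\label{ess}
\|\mathcal M_A(1-\Pi)\|\le1+\epsilon\qquad(0\le A\le A_1).
\end{equation}
Otherwise, letting $\Pi$ increase to the identity, we would find $A_i\to A$ and unit vectors $f_i\rightharpoonup0$ with $\|\mathcal M_{A_i}f_i\|_2>1+\epsilon$. This contradicts Lemma \ref{cpt}(a).

By \eqref{ess}, the spectrum of $\mathcal M_A$ in $|z|>1+\epsilon$ consists of eigenvalues. They are the zeros of the finite determinant
\[
\det\big(1-\Pi(z-\mathcal M_A(1-\Pi))^{-1}\mathcal M_A\Pi\big).
\]
This determinant is holomorphic in $z$, continuous in $(A,z)$, and tends to $1$ as $z\to\infty$, uniformly in $A\le A_1$. By Hurwitz's theorem, and since $\epsilon$ is arbitrary, $\max\{1,\varrho(A)\}$ is continuous in $A$.

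Now $\varrho(0)\le1$ and $\varrho(A)\to\infty$. So $\varrho(A)=\rho^{\beta+3\delta}$ for some $A$, and there is an eigenvalue $\mu$ of this modulus. Let $\zeta_1$ be an eigenfunction. Multiplying by $i$ if necessary, we assume that $\re\zeta_1\ne0$. By smoothing, $\zeta_1\in H^l$ for all $l$. Put $\zeta(t)=S(t,1)\zeta_1$ for $t\ge1$, and extend it to $t>0$ by the scaling relation. This gives the bounds on $\nabla^l\bar\eta$.

\subsection{Decay of the eigenfunction}
Let $w=S(t,1)f$ and $\omega=\curl w$ for $t\in[1,L]$. Put $h=\langle x\rangle/(1+\langle x\rangle/R)$. This weight is radial, and its first and second derivatives are bounded uniformly in $R\ge1$. We have
\[
(\partial_t+\Lambda^{2m}+\bar u\cdot\nabla)(h\omega)=[\Lambda^{2m},h]\omega-h\,w\cdot\nabla\curl\bar u .
\]
The right side is $O(\|w\|_{H^2})$ in $L^2$, uniformly in $R$. For the last term this follows from \eqref{Vb}. For the commutator, split its kernel smoothly at distance $1$. Symmetrize and use Taylor's formula in the near part, and integrate $\omega=\curl w$ by parts in the far part.

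Put $\mathcal Y(f)=\||x|\curl f\|_2$, which is invariant under unitary dilations. Letting $R\to\infty$, we obtain
\begin{equation}\label{Y}
\mathcal Y(S(t,1)f)\le\mathcal Y(f)+C\|f\|_{H^2}\qquad(1\le t\le L).
\end{equation}
Take $1+\epsilon<|\mu|$ in \eqref{ess}. Then $\zeta_1=\sum_{l\ge0}\mu^{-l-1}f^{(l)}$, where $f^{(l)}=(\mathcal M_A(1-\Pi))^l\mathcal M_A\Pi\zeta_1$. By smoothing, $\|f^{(l)}\|_{H^2}\lesssim(1+\epsilon)^l$. By \eqref{Y}, $\mathcal Y(f^{(l+1)})\le\mathcal Y(f^{(l)})+C(1+\epsilon)^l$. Hence $\mathcal Y(\zeta_1)<\infty$, and $\mathcal Y(\zeta(t))$ is bounded on $[1,L]$.

The curl and the divergence of $x^i\zeta$ are therefore bounded in $L^2$, and so is its gradient. Thus $|x|\nabla\zeta$ is bounded in $L^2$ on $[1,L]$. Scaling completes the proof of Proposition \ref{mode}. \qed

\section{Appendix}

\subsection{Two auxiliary lemmas}
The first is a version of the generalized Bernstein inequality of \cite{CMZ07}.

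\begin{lemma}\label{bern}
For $p\in[2,\infty)$ there is $c_0>0$ such that $\int_{\T^2}|f_j|^{p-2}f_j\cdot\Lambda^{2m}f_j\ge c_02^{2mj}\|f_j\|_p^p$ for all $j\ge1$.
\end{lemma}
\begin{proof}
Since $(a-b)\cdot(|a|^{p-2}a-|b|^{p-2}b)\gtrsim|a-b|^p$, the left side dominates $\int_{\R^2}\|f_j(\cdot-y)-f_j\|_p^p|y|^{-2-2m}dy$. Write $f_j=\int2^{2j}k(2^jy)(f_j(\cdot-y)-f_j)\,dy$, where $k$ is a Schwartz function of mean zero. Then apply Jensen's inequality and the bound $|k(y)|\lesssim|y|^{-2-2m}$.
\end{proof}

\begin{lemma}\label{cpt}
Let $w^i$ be solutions on $[1,R]$ in one of the following settings.
\begin{enumerate}
\item[(a)] The equation is \eqref{lin}, with amplitudes $A_i\to A$.
\item[(b)] The equation is \eqref{inner} with zero right side, on the torus $\varrho_i^{-1}\T^2$, where $\varrho_i\in\rho^{\Z}$ and $\varrho_i\to0$. The field $V$ is replaced by $\varrho_i^{2m-1}V(\varrho_i^{2m}t,\varrho_ix)$, and the drifts satisfy $b^i\to0$ in $L^\infty_tL^2_{\rm loc}$. Functions are extended by zero outside the fundamental cell.
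\end{enumerate}
If $w^i(1)\rightharpoonup f$ in $L^2(\R^2)$, then $w^i(R)\rightharpoonup S(R,1)f$ and
\[
\limsup_i\big(\|w^i(R)\|_2^2-\|w^i(1)\|_2^2\big)\le\|S(R,1)f\|_2^2-\|f\|_2^2 .
\]
\end{lemma}
\begin{proof}
The background fields $V^i$ converge to $\bar u$ in $C^1_{\rm loc}$, and $|\nabla V^i|\lesssim(1+|x|)^{-2m}$. The drift does not appear in the energy identity
\[
\|w^i(t)\|_2^2-\|w^i(1)\|_2^2=-2\int_1^t\|\Lambda^mw^i\|_2^2-2\int_1^t\langle w^i\cdot\nabla V^i,w^i\rangle .
\]
So $w^i$ is bounded in $L^\infty_tL^2\cap L^2_tH^m$. By the equation, its pairings with divergence-free $C_c^\infty$ fields are equicontinuous in time. Along a subsequence, $w^i(t)\rightharpoonup w(t)$ for every $t$, and $w^i\to w$ in $L^2_tL^2_{\rm loc}$.

The limit is a weak solution of \eqref{lin}. In case (b), the other periodic cells do not contribute in the limit, because $\Lambda^{2m}$ of a test function decays like $|x|^{-2-2m}$. Hence $w=S(t,1)f$.

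The last term in the energy identity converges, by local strong convergence and the uniform decay of $\nabla V^i$. The dissipation is lower semicontinuous, by Fatou's lemma for the Gagliardo seminorm. Comparison with the energy identity for $w$ finishes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{stab}}
Put $\gamma=(\beta+\frac72\delta)/2m$. By the spectral radius formula, there is $R=L^l$ with $2+\|S(R,1)\|^2\le R^{2\gamma}$. We claim that for small $\varepsilon_0$ the propagator of \eqref{inner} from $t'\in L^\Z$ to $Rt'$ has norm at most $R^\gamma$, whenever both times lie in $[t_0,t_1]$.

If not, take counterexamples with $\varepsilon_0\to0$, and rescale them by $r(t')$. We obtain solutions as in Lemma \ref{cpt}(b), with $\|w^i(1)\|_2=1$ and $\|w^i(R)\|_2>R^\gamma$. Along a subsequence, the lemma gives $\limsup\|w^i(R)\|_2^2\le1+\|S(R,1)\|^2$, a contradiction.

Since $\|\nabla V\|_\infty\lesssim1/t$, Gr\"onwall's inequality handles incomplete periods. So the propagator from $t'$ to $t$ has norm $O((t/t')^\gamma)$.

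Now split the source among the intervals $(2^{-i-1}t,2^{-i}t]$. By the energy estimate, the $i$-th piece produces a solution of norm $O(\Gamma r(2^{-i}t)^{\beta+4\delta})$ at time $2^{-i}t$. At time $t$ its norm is $O(\Gamma r^{\beta+4\delta}2^{-i\delta/4m})$. Summing over $i$ bounds $\|w(t)\|_2$. The energy estimate on $[t/2,t]$ then bounds the dissipation. \qed

\subsection{Proof of Lemma \ref{Leta}}
We have $\eta=\chi\bar\eta+h$, where $h=-\nabla\Delta^{-1}(\nabla\chi\cdot\bar\eta)$ and $\|h\|_{H^{l+1}}\lesssim\|\bar\eta\|_{H^l}$. This gives the first two bounds.

After rescaling to $B_1$, the function $tr^{-3\delta}\nabla\eta$ on $B_r(x)$ is $O((1+|x|/r)^{-1})$ in $L^2$ and $O(1)$ in $H^3$. The inequality $\|f\|_\infty\lesssim\|f\|_2^{2/3}\|f\|_{H^3}^{1/3}$ gives \eqref{etapt}.

Let $\nabla\pi=2(1-\PP)(\bar\eta\cdot\nabla\bar u)$ on $\R^2$, with $\int_{B_1}\pi=0$. The residual in \eqref{etares} is the Leray projection of
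\[
\big(\Lambda_{\T^2}^{2m}(\chi\bar\eta)-\chi\Lambda^{2m}_{\R^2}\bar\eta\big)+V\cdot\nabla h+h\cdot\nabla V+(V\cdot\nabla\chi)\bar\eta+\chi(e\cdot\nabla\bar\eta+\bar\eta\cdot\nabla e)-\pi\nabla\chi .
\]
We check that each term is $O(r^{\beta+3\delta-m})$ in $L^2$.
\begin{itemize}
\item The first term is $O(\|\bar\eta\|_{H^m})$. Indeed, $[\Lambda^{2m},\chi]$ maps $H^m$ to $L^2$, and the periodic images contribute $O(\|\chi\bar\eta\|_1)$.
\item By \eqref{Vb}, $\|V\|_\infty+\|\nabla V\|_{2/m}+\|\nabla\bar u\|_{2/m}\lesssim r^{-m}$. With $H^1\subset L^{2/(1-m)}$, this handles the next three terms.
\item For the terms containing $e$, use $|e|\lesssim|x|$ and the weighted bound on $\nabla\bar\eta$.
\item Finally, $\|\pi\|_{L^2(B_1)}\lesssim\|\nabla\pi\|_{2/(1+m)}\lesssim\|\bar\eta\|_2\|\nabla\bar u\|_{2/m}$.
\end{itemize}
Since $r^{-m}=t^{-1}r^m\le t^{-1}r^\delta$, this proves \eqref{etares}. \qed

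\end{document}
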